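# Manifolds with (n−1)-positive curvature operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed orientable Riemannian $n$-manifold with $(n-1)$-positive curvature operator is a rational homology sphere if $n\ge 32$ or $n=5$. The threshold $n-1$ is optimal; the best previous one in high dimensions was $\lceil n/2\rceil+\varepsilon$. The same hypothesis forces $b_2=0$ for every $n\geq5$, which answers a question of Petersen and Wink in these dimensions. In all dimensions and degrees we show that $\frac{p(n-p)}4$-positivity forces $b_p=0$. The two tools are a dimension-free lower bound for the Weitzenböck operator and a nonlinear Bochner formula that applies where this operator is indefinite.

## 1. Introduction

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of a curvature operator $R$. For real $k>0$ put
$$\Sigma_k(R)=\lambda_1+\dots+\lambda_{\lfloor k\rfloor}+(k-\lfloor k\rfloor)\lambda_{\lfloor k\rfloor+1}.$$
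Then $R$ is *$k$-positive* if $\Sigma_k(R)>0$ and *$k$-nonnegative* if $\Sigma_k(R)\ge0$. These conditions weaken as $k$ grows. Throughout, $M$ is a closed connected Riemannian manifold of dimension $n$.

### Previous results

Meyer [M] proved that a positive curvature operator forces $b_p(M)=0$ for $0<p<n$. Böhm and Wilking [BW] proved that 2-positivity makes $M$ a spherical space form.

Petersen and Wink [PW] proved that $(n-p)$-positivity gives $b_p=b_{n-p}=0$ for $1\le p\le n/2$. Hence $\lceil n/2\rceil$-positivity kills all intermediate Betti numbers. They exhibited, for every $n\ge4$, an $(n-1)$-positive algebraic curvature operator whose Weitzenböck term is negative on some 2-form. They also asked whether there are closed simply connected manifolds with $(n-1)$-positive curvature operator and large $b_2$.

Recently Wink [W] used the Bianchi identity to improve $n-p$ to $n-p+\varepsilon$ for $3\le p\le n/2$, and to $9/2$ for $(n,p)=(6,3)$. He conjectured that $\frac{p(n-p)}2$-positivity gives $b_p=0$ for $2\le p\le n-2$. In particular, he conjectured that orientable manifolds with $(n-2)$-positive curvature operator are real homology spheres.

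### New results

**Theorem A.** *Let $n=5$ or $n\ge32$. If $M$ has $(n-1)$-positive curvature operator, then $b_p(M)=0$ for $0<p<n$.*

The threshold is optimal, because $S^1\times S^{n-1}$ is $k$-positive for every real $k>n-1$. Some restriction on $n$ is necessary, because $\mathbb{CP}^2$ is 3-positive. In the stated dimensions, Theorem A is stronger than Wink's homology sphere conjecture.

Theorem A follows from the next two results. Let $K(R)$ be the Weitzenböck operator, so that the Hodge Laplacian is $\nabla^*\nabla+K(R)$. Let $R_-\geq 0$ denote the negative part of $R$.

**Theorem B.** *In every dimension and on forms of every degree, every algebraic curvature operator satisfies*
$$K(R)\ \ge\ -4\operatorname{tr}R_-. \tag{1.1}$$
*Consequently $K(R)\ge4\,\Sigma_{p(n-p)/4}(R)$ on $p$-forms, for $0<p<n$. If $M$ has $\frac{p(n-p)}4$-positive curvature operator, then $b_p(M)=0$. If it is $\frac{p(n-p)}4$-nonnegative, then every harmonic $p$-form is parallel.*

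This is Wink's general conjecture with $4$ in place of $2$. The method of [PW] gives (1.1) with the constant $\min\{p,n-p\}$. In the middle degree the threshold rises from about $n/2$ to $n^2/16$. The order $p(n-p)$ is optimal, since $S^p\times S^{n-p}$ is $k$-positive for all $k>p(n-p)$.

**Theorem C.** *Let $M$ have $(n-1)$-positive curvature operator. Then $b_p(M)=b_{n-p}(M)=0$ in each of the following cases:*

1. *$p=2$ and $n\ge5$;*
2. *$p\ge3$ and $n\ge2p^2$.*

Part 1 answers the question of Petersen and Wink negatively in every dimension $n\ge5$. Their algebraic example shows that it cannot be deduced from positivity of $K(R)$.

**Corollary D.** *For every $n\ge5$, if $M$ has $(n-4)$-positive curvature operator, then $b_p(M)=0$ for $0<p<n$.*

We do not obtain Wink's conjectured constant $2$, and we do not prove Theorem A for $6\le n\le31$. We also do not settle the questions in [PW] on torsion and diffeomorphism type, or the question on $b_2$ in dimension four.

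### Methods

To prove Theorem B we take a pair, consisting of a curvature operator and a form, that violates (1.1) as much as possible among all degrees at once. We vary the operator by $GL(n)$, which preserves the Bianchi identity. We vary the form by wedging and contracting with 2-forms. The resulting conditions contradict an inequality obtained from anticommutators of cubic Clifford elements. Such anticommutators are a known device in fermionic many-body theory; see Christiansen [C], who credits Bell.

To prove Theorem C we add to Bochner's formula a classical identity for symmetric 2-tensors (cf. [BE]), applied to the stress-energy tensor of the harmonic form. A different nonlinear formula, for 2-forms in dimension four, was given by Stern [S].

## 2. Notation and standard facts

Let $V=\mathbb R^n$. For matrices put $(A,A')=\operatorname{tr}(A^TA')$ and $\|A\|^2=(A,A)$. Identify $e_i\wedge e_j$ with the skew matrix $e_ie_j^T-e_je_i^T$. The usual inner product on $\Lambda^2V$ is then $\langle L,L'\rangle=\frac12(L,L')$, with norm $|L|$. Braces denote anticommutators.

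On the full exterior algebra $\Lambda V$ let $a^*(v)=v\wedge\cdot$, let $a(v)$ be its adjoint, and put $a_i=a(e_i)$. Then $\{a_i,a_j^*\}=\delta_{ij}$ and $\{a_i,a_j\}=0$. For any matrix $A$ set
$$\tau_{ij}=a_i^*a_j-\tfrac12\delta_{ij},\qquad E(A)=\sum A_{ij}\tau_{ij}.$$
Thus $E(A)^*=E(A^T)$. For skew $L$, the operator $E(L)$ is the standard action of $\mathfrak{so}(n)$ on forms.

Every symmetric operator on $\Lambda^2V$ can be written as
$$R=\sum_\alpha\varepsilon_\alpha L_\alpha\otimes L_\alpha,\qquad \varepsilon_\alpha=\pm1.$$
It is an algebraic curvature operator exactly when the Bianchi identity
$$\sum\varepsilon_\alpha L_\alpha\wedge L_\alpha=0 \tag{2.1}$$
holds. In that case (see [P], [PW])
$$\operatorname{Ric}=\sum\varepsilon_\alpha L_\alpha L_\alpha^T,\qquad K(R)=-\sum\varepsilon_\alpha E(L_\alpha)^2.$$
The identity operator $I$ satisfies $K(I)=p(n-p)$ on $\Lambda^pV$.

We use one standard fact about the reaction term of the Ricci flow [H], [BW]. If $R$ is an algebraic curvature operator, then so is
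$$R^2+R^\#=\sum_{\alpha,\beta}\varepsilon_\alpha\varepsilon_\beta\Big(\langle L_\alpha,L_\beta\rangle L_\alpha\otimes L_\beta+\tfrac12[L_\alpha,L_\beta]\otimes[L_\alpha,L_\beta]\Big), \tag{2.2}$$
and its trace is $\frac12\|\operatorname{Ric}\|^2$.

Finally, with $\mu=\lambda_{\lceil k\rceil}$, the definition of $\Sigma_k$ gives
$$\Sigma_k(R)=k\mu-\operatorname{tr}(R-\mu I)_-. \tag{2.3}$$
Writing $\operatorname{tr}(RS)=\mu\operatorname{tr}S+\operatorname{tr}((R-\mu I)S)$, we recover the basic estimate of [PW] for symmetric operators $S$ on $\Lambda^2V$:
$$0\le kS\le(\operatorname{tr}S)I\quad\Longrightarrow\quad \operatorname{tr}(RS)\ge\frac{\operatorname{tr}S}{k}\,\Sigma_k(R). \tag{2.4}$$

## 3. Proof of Theorem B

Fix an algebraic curvature operator $R=\sum\varepsilon_\alpha L_\alpha\otimes L_\alpha$ and write $K=K(R)$. For skew $L$ let $B_L^*=\frac12\sum L_{ij}a_i^*a_j^*$ be wedge product with $L$, and let $B_L$ be its adjoint. The anticommutation relations give
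$$[B_L^*,a(v)]=a^*(Lv),\qquad [a^*(v),B_L]=a(Lv), \tag{3.1}$$
$$[E(A),B_L^*]=B^*_{AL+LA^T},\qquad [B_L^*,B_{L'}]=E(LL'^T). \tag{3.2}$$
Define
$$H=\sum\varepsilon_\alpha\{B_{L_\alpha},B_{L_\alpha}^*\},\qquad O_i=[H,a_i]=\sum\varepsilon_\alpha\{B_{L_\alpha},a^*(L_\alpha e_i)\}.$$

**Lemma 3.1.** *We have $K=\operatorname{tr}R-H$ and*
$$\sum_i\{O_i,O_i^*\}=\|\operatorname{Ric}\|^2+2\sum_{\alpha,\beta}\varepsilon_\alpha\varepsilon_\beta E([L_\alpha,L_\beta])^2 .$$

*Proof.* Put $c(v)=a(v)+a^*(v)$ and $d(v)=a(v)-a^*(v)$. The $2n$ operators $c_i,d_i$ anticommute pairwise, with $c_i^2=1$ and $d_i^2=-1$. Let
$$F_L=\tfrac14\sum L_{ij}c_ic_j,\qquad G_L=-\tfrac14\sum L_{ij}d_id_j.$$
These are commuting representations of $\mathfrak{so}(n)$. They satisfy
$$F_L+G_L=E(L),\qquad F_L-G_L=B_L^*-B_L,$$
$$[F_L,c(v)]=c(Lv),\qquad [G_L,d(v)]=d(Lv),\qquad [F_L,d(v)]=[G_L,c(v)]=0.$$
We use the subscript $\alpha$ for $L_\alpha$ and the subscript $\alpha\beta$ for $[L_\alpha,L_\beta]$.

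Both $F_L^2+\frac14|L|^2$ and $G_L^2+\frac14|L|^2$ are linear functions of $L\wedge L$. So (2.1) gives
$$\sum\varepsilon_\alpha F_\alpha^2=\sum\varepsilon_\alpha G_\alpha^2=-\tfrac14\operatorname{tr}R. \tag{3.3}$$
It also gives $\sum\varepsilon_\alpha (B_\alpha^*)^2=\sum\varepsilon_\alpha B_\alpha^2=0$. Summing the identity $E(L_\alpha)^2+(B_\alpha^*-B_\alpha)^2=2F_\alpha^2+2G_\alpha^2$ with signs yields $K+H=\operatorname{tr}R$.

By (3.3), $K=\frac12\operatorname{tr}R-2\sum\varepsilon_\alpha F_\alpha G_\alpha$. Hence $[K,c_i]=-2\sum\varepsilon_\alpha c(L_\alpha e_i)G_\alpha$. Since
$$\sum_ic(L_\alpha e_i)c(L_\beta e_i)=2\langle L_\alpha,L_\beta\rangle-2F_{\alpha\beta},$$
we obtain
$$\sum_i[K,c_i]^2=\sum\varepsilon_\alpha\varepsilon_\beta\big(8\langle L_\alpha,L_\beta\rangle G_\alpha G_\beta-4F_{\alpha\beta}G_{\alpha\beta}\big).$$
Applying (3.3) to the curvature operator (2.2) gives
$$\sum\varepsilon_\alpha\varepsilon_\beta\big(\langle L_\alpha,L_\beta\rangle G_\alpha G_\beta+\tfrac12G_{\alpha\beta}^2\big)=-\tfrac18\|\operatorname{Ric}\|^2.$$
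Therefore
$$-\sum_i[K,c_i]^2=\|\operatorname{Ric}\|^2+4\sum\varepsilon_\alpha\varepsilon_\beta\big(G_{\alpha\beta}^2+F_{\alpha\beta}G_{\alpha\beta}\big).$$
The same computation with $d$ in place of $c$ gives
$$\sum_i[K,d_i]^2=\|\operatorname{Ric}\|^2+4\sum\varepsilon_\alpha\varepsilon_\beta\big(F_{\alpha\beta}^2+F_{\alpha\beta}G_{\alpha\beta}\big).$$
Finally $[K,c_i]=O_i^*-O_i$ and $[K,d_i]=-(O_i+O_i^*)$. Thus $2\{O_i,O_i^*\}=[K,d_i]^2-[K,c_i]^2$, and averaging the last two displays proves the lemma. ∎

Fix a unit vector $X\in\Lambda V$, and write $\langle T\rangle=\langle TX,X\rangle$ for operators $T$. Define a symmetric matrix $m$ by requiring
$$(m,A)=\sum\varepsilon_\alpha\big\langle\{B_{L_\alpha},B^*_{AL_\alpha+L_\alpha A}\}\big\rangle\qquad\text{for all symmetric }A.$$
For skew matrices $L,\sigma$ put
$$\Phi(L,\sigma)=|E(L\sigma)X|^2+|E(\sigma L)X|^2\ \ge\ \tfrac12|E([L,\sigma])X|^2. \tag{3.4}$$

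**Lemma 3.2.** *We have*
$$(m,m-\operatorname{Ric})\le-\tfrac12\sum_{\alpha,\beta}\varepsilon_\alpha\varepsilon_\beta|E([L_\alpha,L_\beta])X|^2.$$

*Proof.* For symmetric $A$ and skew $L$,
$$\sum_i[a^*(Ae_i),a^*(Le_i)]=-2B^*_{AL+LA},\qquad \sum_i\big\{[a^*(Ae_i),B_L],a^*(Le_i)\big\}=(A,LL^T).$$
Hence $\sum_i\langle[a^*(Ae_i),O_i]\rangle=(A,\operatorname{Ric}-2m)$. Choose $A=\operatorname{Ric}-2m$. Then
$$0\le\sum_i\Big(|(O_i-a(Ae_i))X|^2+|(O_i^*+a^*(Ae_i))X|^2\Big)=\sum_i\langle\{O_i,O_i^*\}\rangle-\|A\|^2.$$
Now apply Lemma 3.1, noting that $\|A\|^2-\|\operatorname{Ric}\|^2=4(m,m-\operatorname{Ric})$. ∎

**Lemma 3.3.** *Suppose $X$ is an eigenvector for the smallest eigenvalue of $K$ on all of $\Lambda V$. Then for every skew matrix $\sigma$,*
$$\sum_\alpha\varepsilon_\alpha\Phi(L_\alpha,\sigma)\le(m,\sigma\sigma^T).$$

*Proof.* By Lemma 3.1, $HX=hX$, where $h$ is the largest eigenvalue of $H$. Therefore
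$$\big\langle[B_\sigma^*,[B_\sigma,H]]\big\rangle=\langle(h-H)B_\sigma X,B_\sigma X\rangle+\langle(h-H)B_\sigma^*X,B_\sigma^*X\rangle\ge0.$$
By (3.2), $[B_\sigma,H]=-\sum\varepsilon_\alpha\{B_{L_\alpha},E(L_\alpha\sigma^T)\}$. Applying (3.2) again, with $A=\sigma\sigma^T$,
$$[B_\sigma^*,[B_\sigma,H]]=\sum\varepsilon_\alpha\Big(\{B_{L_\alpha},B^*_{AL_\alpha+L_\alpha A}\}-\{E(\sigma L_\alpha^T),E(L_\alpha\sigma^T)\}\Big).$$
Applying $\langle\,\cdot\,\rangle$ to the right side gives $(m,A)-\sum\varepsilon_\alpha\Phi(L_\alpha,\sigma)$. ∎

**Lemma 3.4.** *Let $\sigma_\alpha$ be pairwise orthogonal skew matrices, and put $\nu=\sum\sigma_\alpha\sigma_\alpha^T$. Then*
$$\sum_{\alpha,\beta}\Phi(\sigma_\alpha,\sigma_\beta)\le2\sum_\alpha|\sigma_\alpha|^4+\tfrac12\|\nu\|^2.$$

*Proof.* Direct expansion gives
$$\{\tau_{ij},\tau_{kl}\}=2a_i^*a_k^*a_la_j+\delta_{jk}a_i^*a_l+\delta_{il}a_k^*a_j-\delta_{ij}a_k^*a_l-\delta_{kl}a_i^*a_j+\tfrac12\delta_{ij}\delta_{kl}.$$
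Apart from its last term, the right side is antisymmetric in $j,l$. Thus
$$\{\tau_{ij},\tau_{kl}\}+\{\tau_{il},\tau_{kj}\}=\tfrac12(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{jk}). \tag{3.5}$$
Define matrices $N^{xy}$ by $N^{xy}_{il}=\sum_\alpha(\sigma_\alpha)_{ix}(\sigma_\alpha)_{ly}$. Multiply (3.5) by
$$\sum_{\alpha,\beta}(\sigma_\alpha\sigma_\beta^T)_{ij}(\sigma_\beta\sigma_\alpha^T)_{kl}=\sum_{x,y}N^{xy}_{il}N^{xy}_{jk},$$
sum over $i,j,k,l$, and apply $\langle\,\cdot\,\rangle$. The result is
$$\sum_{\alpha,\beta}\Phi(\sigma_\alpha,\sigma_\beta)+\sum_{x,y}\big\langle\{E(N^{xy}),E(N^{xy})^*\}\big\rangle=\tfrac12\sum_{\alpha,\beta}\Big((\operatorname{tr}\sigma_\alpha\sigma_\beta^T)^2+\|\sigma_\alpha\sigma_\beta^T\|^2\Big).$$
The second sum on the left is nonnegative. The right side equals $2\sum|\sigma_\alpha|^4+\frac12\|\nu\|^2$. ∎

**Lemma 3.5.** *Let $\rho=\sum L_\alpha L_\alpha^T$. Then $|\langle R\sigma,\sigma\rangle|\le\frac12(\rho,\sigma\sigma^T)$ for every skew $\sigma$.*

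*Proof.* We have $\langle L\wedge L,\sigma\wedge\sigma\rangle=2\langle L,\sigma\rangle^2-\operatorname{tr}(L\sigma L\sigma)$. By (2.1),
$$\langle R\sigma,\sigma\rangle=\tfrac12\sum\varepsilon_\alpha\operatorname{tr}(L_\alpha\sigma L_\alpha\sigma).$$
Now use $|\operatorname{tr}(L\sigma L\sigma)|\le\|L\sigma\|^2=(LL^T,\sigma\sigma^T)$. ∎

**Proof of Theorem B.** Suppose (1.1) fails in dimension $n$. Minimize $\langle K(R)X,X\rangle+4\operatorname{tr}R_-$ over the compact set of unit vectors $X\in\Lambda V$ and algebraic curvature operators with $\operatorname{tr}|R|=1$. The minimum is some $-\delta<0$, attained at a pair $(R,X)$.

Then $X$ is an eigenvector for the smallest eigenvalue of $K(R)$. By homogeneity, every algebraic curvature operator $R'$ satisfies
$$\langle K(R')\rangle+4\operatorname{tr}R'_-+\delta\operatorname{tr}|R'|\ge0, \tag{3.6}$$
with equality at $R'=R$.

Take a spectral decomposition $R=\sum\varepsilon_\alpha L_\alpha\otimes L_\alpha$, so that the $L_\alpha$ are pairwise orthogonal. Let $\mathcal P$ and $\mathcal N$ be the sets of indices with $\varepsilon_\alpha=1$ and $\varepsilon_\alpha=-1$. Put
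$$\rho=\sum_\alpha L_\alpha L_\alpha^T,\qquad \nu=\sum_{\beta\in\mathcal N}L_\beta L_\beta^T.$$
These matrices are positive semidefinite, $\rho\ne0$, and $\operatorname{Ric}=\rho-2\nu$.

For symmetric $A$ let $L_\alpha(t)=e^{tA}L_\alpha e^{tA}$ and $R(t)=\sum\varepsilon_\alpha L_\alpha(t)\otimes L_\alpha(t)$. Condition (2.1) is $GL(n)$-invariant, so $R(t)$ is an algebraic curvature operator. Moreover
$$\operatorname{tr}R(t)_-\le\sum_{\beta\in\mathcal N}|L_\beta(t)|^2,\qquad \operatorname{tr}|R(t)|\le\sum_\alpha|L_\alpha(t)|^2,$$
with equality at $t=0$. By (3.6), the smooth function
$$f(t)=\langle K(R(t))\rangle+4\sum_{\beta\in\mathcal N}|L_\beta(t)|^2+\delta\sum_\alpha|L_\alpha(t)|^2$$
is nonnegative and vanishes at $0$. Using $K=\operatorname{tr}R-H$ and $\langle L,AL+LA\rangle=(A,LL^T)$, we find
$$0=f'(0)=2(A,\operatorname{Ric}-m+4\nu+\delta\rho).$$
Since $A$ is arbitrary,
$$m=\operatorname{Ric}+4\nu+\delta\rho=(1+\delta)\rho+2\nu. \tag{3.7}$$

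For $\beta\in\mathcal N$ we have $\langle RL_\beta,L_\beta\rangle=-|L_\beta|^4$. Lemma 3.5 therefore gives
$$2\sum_{\beta\in\mathcal N}|L_\beta|^4\le(\rho,\nu). \tag{3.8}$$
Combining these facts,
$$\begin{aligned}
(m,4\nu+\delta\rho)&\le\sum_{\alpha\in\mathcal P,\,\beta\in\mathcal N}|E([L_\alpha,L_\beta])X|^2&&\text{by (3.7) and Lemma 3.2}\\
&\le2\sum_{\alpha\in\mathcal P,\,\beta\in\mathcal N}\Phi(L_\alpha,L_\beta)&&\text{by (3.4)}\\
&\le2(m,\nu)+2\sum_{\alpha,\beta\in\mathcal N}\Phi(L_\alpha,L_\beta)&&\text{by Lemma 3.3}\\
&\le2(m,\nu)+2(\rho,\nu)+\|\nu\|^2&&\text{by Lemma 3.4 and (3.8)}\\
&\le4(m,\nu)&&\text{by (3.7).}
\end{aligned}$$
Thus $\delta(m,\rho)\le0$. But (3.7) gives $(m,\rho)\ge\|\rho\|^2>0$. This contradiction proves (1.1).

Now let $k=p(n-p)/4$ and $\mu=\lambda_{\lceil k\rceil}$. On $p$-forms, (1.1) and (2.3) give
$$K(R)=4k\mu+K(R-\mu I)\ge4k\mu-4\operatorname{tr}(R-\mu I)_-=4\Sigma_k(R).$$
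The remaining statements follow because a harmonic form $\omega$ satisfies $\int_M\big(|\nabla\omega|^2+\langle K(R)\omega,\omega\rangle\big)=0$. ∎

## 4. A nonlinear Bochner formula

To a $p$-form $\omega$ associate the symmetric tensor $\gamma=\gamma_\omega$ with components
$$\gamma_{jk}=\langle a_j\omega,a_k\omega\rangle.$$
It satisfies $0\le\gamma\le|\omega|^2$ and $\operatorname{tr}\gamma=p|\omega|^2$, so $\|\gamma\|^2\le p|\omega|^4$.

For a constant $\theta\ge0$ define an operator $S_\theta\ge0$ on $\Lambda^2V$ by
$$\langle S_\theta L,L\rangle=|\omega|^2|E(L)\omega|^2+\frac\theta2\|[L,\gamma]\|^2.$$
In an eigenbasis of $\gamma$, with eigenvalues $\gamma_i$, the last term is $\theta\sum_{i<j}(\gamma_i-\gamma_j)^2L_{ij}^2$. Consequently
$$\operatorname{tr}(RS_\theta)=|\omega|^2\langle K(R)\omega,\omega\rangle+\theta\sum_{i<j}\sec(e_i,e_j)(\gamma_i-\gamma_j)^2, \tag{4.1}$$
$$\operatorname{tr}S_\theta=p(n-p)|\omega|^4+\theta\big(n\|\gamma\|^2-p^2|\omega|^4\big). \tag{4.2}$$

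**Proposition 4.1.** *Let $\omega$ be a harmonic $p$-form on $M$. Put $u_i=\langle\nabla_i\omega,\omega\rangle$, $T_{ijk}=\nabla_i\gamma_{jk}$, and*
$$\mathcal D_\theta=|\omega|^2|\nabla\omega|^2+(2-\theta)|u|^2+\theta\sum T_{ijk}T_{jik}.$$
*Then*
$$\int_M\big(\mathcal D_\theta+\operatorname{tr}(RS_\theta)\big)=0.$$

*Proof.* With $\Delta=\operatorname{div}\nabla$, Bochner's formula gives
$$\tfrac14\Delta|\omega|^4=|\omega|^2\big(|\nabla\omega|^2+\langle K(R)\omega,\omega\rangle\big)+2|u|^2.$$
Since $\omega$ is closed and coclosed, $\sum a_i^*\nabla_i\omega=\sum a_i\nabla_i\omega=0$. Hence
$$\sum_i\nabla_i\gamma_{ik}=\sum_i\langle\omega,a_i^*a_k\nabla_i\omega\rangle=u_k.$$
Let $W_i=\sum_{j,k}(\gamma_{jk}\nabla_j\gamma_{ik}-\gamma_{ik}\nabla_j\gamma_{jk})$. Then
$$\operatorname{div}W=\sum T_{ijk}T_{jik}-|u|^2+\sum\gamma_{jk}(\nabla_i\nabla_j-\nabla_j\nabla_i)\gamma_{ik}.$$
By the Ricci identity, the last sum equals $\sum_{i<j}\sec(e_i,e_j)(\gamma_i-\gamma_j)^2$ in an eigenbasis of $\gamma$. Integrate $\frac14\Delta|\omega|^4+\theta\operatorname{div}W$ and use (4.1). ∎

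**Corollary 4.2.** *Let $M$ have $(n-1)$-positive curvature operator, and let $\omega$ be a harmonic $p$-form with $0<p<n$. Suppose that, for some constant $\theta\geq0$,*
$$\text{(G)}\quad\mathcal D_\theta\ge0\qquad\text{and}\qquad\text{(E)}\quad(n-1)S_\theta\le(\operatorname{tr}S_\theta)I$$
*hold at every point. Then $\omega=0$.*

*Proof.* By (2.4), $\operatorname{tr}(RS_\theta)>0$ wherever $\omega\ne0$. Apply Proposition 4.1. ∎

Both conditions are homogeneous in $\omega$ and hold trivially at its zeros. When checking them at a point we may therefore assume $|\omega|=1$.

## 5. Proof of Theorem C for p ≥ 3

**Lemma 5.1.** *If $0\le\theta\le1/p$, then $\mathcal D_\theta\ge(1-p\theta)|\omega|^2|\nabla\omega|^2$.*

*Proof.* Since $T_{ijk}$ is symmetric in $j,k$,
$$0\le\sum(T_{ijk}+T_{jki}+T_{kij})^2=3\sum T_{ijk}^2+6\sum T_{ijk}T_{jik}. \tag{5.1}$$
With $\psi=\nabla_i\omega$ we have $\nabla_i\gamma=\frac12(\gamma_{\omega+\psi}-\gamma_{\omega-\psi})$, which is bilinear in $\omega$ and $\psi$. The two matrices on the right are positive semidefinite. So if $|\omega|=|\psi|=1$, the squared norm of this expression is at most
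$$\tfrac p4\big(|\omega+\psi|^4+|\omega-\psi|^4\big)=2p\big(1+\langle\omega,\psi\rangle^2\big).$$
By bilinearity, $\|\nabla_i\gamma\|^2\le2p(|\omega|^2|\nabla_i\omega|^2+u_i^2)$ in general. Together with (5.1) this gives
$$\sum T_{ijk}T_{jik}\ge-p\big(|\omega|^2|\nabla\omega|^2+|u|^2\big).$$
The lemma follows because $2-\theta-p\theta\ge0$. ∎

Let $p\ge3$ and $n\ge2p^2$, and set
$$\theta=\frac{2(p-1)}{n-2p}\le\frac1p,\qquad \theta'=\frac{n\theta}{n-1}\in[\theta,1].$$
Condition (G) holds by Lemma 5.1. For $|\omega|=1$, formula (4.2) becomes
$$\frac{\operatorname{tr}S_\theta}{n-1}=p+\theta'\Big(\|\gamma\|^2-\frac p2\Big). \tag{5.2}$$

To prove (E), write a unit bivector in normal form:
$$L=\sum_js_j\,e_{2j-1}\wedge e_{2j},\qquad s_1\ge s_2\ge\dots\ge0,\qquad \sum s_j^2=1.$$
Let $\Pi_j$ be the orthogonal projection of $\Lambda^pV$ onto the span of the monomials that contain exactly one of $e_{2j-1},e_{2j}$. Put $y_j=\langle\Pi_j\omega,\omega\rangle\in[0,1]$ and $z=\sum y_j^2$. Since $\sum\Pi_j\le p$, we have $z\le p$.

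The skew operators $E(e_{2j-1}\wedge e_{2j})$ commute and have squares $-\Pi_j$. Diagonalizing them simultaneously over $\mathbb C$ gives
$$-E(L)^2\le\Big(\sum s_j\Pi_j\Big)^2\le\sqrt p\sum s_j\Pi_j.$$
Therefore
$$|E(L)\omega|^2\le\sqrt p\sum s_jy_j=\frac{p+z}2-\frac12\sum_j(\sqrt p\,s_j-y_j)^2. \tag{5.3}$$

Next split $\gamma$ into $2\times2$ blocks $\gamma^{jk}$. If $n$ is odd, first pad $\gamma$ and $L$ with a zero row and column.

- For $j\ne k$, the $(j,k)$ block of $[L,\gamma]$ has squared norm at most $(s_j+s_k)^2\|\gamma^{jk}\|^2\le2\|\gamma^{jk}\|^2$.
- The $(j,j)$ block has squared norm $4s_j^2\|\gamma_0^{jj}\|^2$, where $\gamma_0^{jj}$ is the trace-free part of $\gamma^{jj}$.

We have $\operatorname{tr}\gamma^{jj}\ge y_j$, and $\|\gamma_0^{jj}\|^2\le\frac12$ because $0\le\gamma\le1$. Also $s_j^2\le\frac12$ for $j\ge2$. It follows that $\|\gamma\|^2\ge z/2$ and
$$\tfrac12\|[L,\gamma]\|^2\le\|\gamma\|^2-\frac z2+\max\{s_1^2-\tfrac12,\,0\}. \tag{5.4}$$

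If $s_1^2>\frac12$, then $\sqrt p\,s_1\ge\sqrt3\,s_1>1\ge y_1$, and so
$$(\sqrt p\,s_1-y_1)^2\ge(\sqrt3\,s_1-1)^2=s_1^2-\tfrac12+2\big(s_1-\tfrac{\sqrt3}2\big)^2\ge s_1^2-\tfrac12.$$
As $\theta\le\frac12$, the last term of (5.3) absorbs $\theta$ times the last term of (5.4). Hence
$$\begin{aligned}
\langle S_\theta L,L\rangle&\le p-\frac{p-z}2+\theta\Big(\|\gamma\|^2-\frac z2\Big)\\
&\le p-\theta'\,\frac{p-z}2+\theta'\Big(\|\gamma\|^2-\frac z2\Big)=\frac{\operatorname{tr}S_\theta}{n-1},
\end{aligned}$$
by (5.2). This is (E). Corollary 4.2 gives $b_p(M)=0$. Applying this to the orientation cover and using Poincaré duality gives $b_{n-p}(M)=0$ as well. ∎

## 6. Proof of Theorem C for p = 2

We verify (E) and (G) with
$$\theta=2\quad(n=5),\qquad \theta=\tfrac54\quad(n=6),\qquad \theta=\tfrac2{n-4}\quad(n\ge7).$$

At the given point write $\omega=\sum s_j\,e_{2j-1}\wedge e_{2j}$ with $\sum s_j^2=1$. Viewing $\omega$ as a skew matrix, we have $\gamma=-\omega^2$ and $E(L)\omega=[L,\omega]$.

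Choose a unitary basis $f_a$ of $V\otimes\mathbb C$, indexed by $a=\pm1,\dots,\pm\lfloor n/2\rfloor$ and also by $a=0$ if $n$ is odd, such that
$$\overline{f_a}=f_{-a},\qquad \omega f_a=\sqrt{-1}\,x_af_a,\qquad x_{\pm j}=\pm s_j,\qquad x_0=0.$$

### Condition (E)

The bivectors $f_a\wedge f_b$ form an eigenbasis of $S_\theta$, with eigenvalues
$$\ell=(x_a+x_b)^2+\theta D,\qquad D=(x_a^2-x_b^2)^2.$$
If $b=-a$, then $\ell=0$. Otherwise write $x_a^2+x_b^2=1-y$ with $0\le y\le1$. Then
$$\ell\le2(1-y)+\theta D,\qquad \|\gamma\|^2=2\sum s_j^4\ge(1-y)^2+D.$$
By (4.2),
$$\operatorname{tr}S_\theta-(n-1)\ell\ \ge\ -2+2(n-1)y+\theta(n-4-2ny+ny^2). \tag{6.1}$$
For $n\le6$ there is at most one index $j\notin\{|a|,|b|\}$. Then $\|\gamma\|^2=(1-y)^2+D+2y^2$, so we may add $2n\theta y^2$ to the right side of (6.1).

- If $n\ge7$, the right side of (6.1) is at least $2y(n-1-n\theta)\ge0$.
- If $n=6$, the improved bound is $\frac12(1-10y+45y^2)>0$.
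- If $n=5$, the improved bound is $30y^2-12y$. When $a,b\ne0$ we have $y=0$, and the bound is $0$. When one index is $0$ we have $\ell=(1-y)+\theta D$, which adds $4(1-y)$ and gives $4-16y+30y^2>0$.

This proves (E).

### Condition (G)

Extend tensors complex multilinearly, and put $A_{abc}=(\nabla_{f_a}\omega)(f_b,f_c)$. Differentiating $\gamma=-\omega^2$ gives
$$T_{abc}=\sqrt{-1}\,(x_b-x_c)A_{abc}.$$
Since $\theta\le2$, it suffices to prove that
$$\mathcal E:=\tfrac12\sum|A_{abc}|^2+\theta\sum T_{abc}\overline{T_{bac}}\ \ge\ 0.$$
We group the terms according to the multiset of their indices.

**Repeated indices.** The multiset $\{a,a,c\}$ contributes $|A_{aac}|^2+\theta|T_{aac}|^2\ge|A_{aac}|^2$.

**Distinct indices.** Put $(\xi,\eta,\zeta)=(A_{abc},A_{bca},A_{cab})$. Then $\xi+\eta+\zeta=0$, because $d\omega=0$. Let
$$v_1=(x_b-x_c)\xi,\qquad v_2=(x_c-x_a)\eta,\qquad v_3=(x_a-x_b)\zeta.$$
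The six terms $T\overline T$ with these indices sum to $|\sum v_i|^2-\sum|v_i|^2$. On the plane $\xi+\eta+\zeta=0$ we have
$$2\sum|v_i|^2=\Big|\sum v_i\Big|^2+|x_a\xi+x_b\eta+x_c\zeta|^2.$$
Indeed, both sides are Hermitian forms with real coefficients on this plane, and by the parallelogram law they agree at $(1,-1,0)$, $(0,1,-1)$ and $(-1,0,1)$. The set $\{a,b,c\}$ therefore contributes
$$q=|\xi|^2+|\eta|^2+|\zeta|^2+\frac\theta2\Big|\sum v_i\Big|^2-\frac\theta2|x_a\xi+x_b\eta+x_c\zeta|^2.$$
If no two of $a,b,c$ are opposite, then $x_a^2+x_b^2+x_c^2\le1$, and $q\ge0$ by Cauchy–Schwarz.

Otherwise we may take $(a,b)=(j,-j)$ with $j>0$ and $j\ne|c|$. Put $s=s_j$, $x=x_c$, and
$$t=t_{jc}=\xi-\eta=A_{j,-j,c}+A_{-j,j,c}.$$
Then $s^2+x^2\le1$ and
$$q=\tfrac12|t|^2+\tfrac32|\zeta|^2+\frac\theta2\big(|3s\zeta-xt|^2-|st+x\zeta|^2\big).$$
We claim that for $0\le\theta\le2$,
$$q\ge w_{jc}|t_{jc}|^2,\qquad w_{jc}=\frac12-\frac\theta2\Big(s_j^2+\frac35x_c^2\Big). \tag{6.2}$$
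Both sides are affine in $\theta$, and the case $\theta=0$ is clear. For $\theta=2$,
$$q=\big(\tfrac12+x^2-s^2\big)|t|^2+\big(\tfrac32+9s^2-x^2\big)|\zeta|^2-8sx\operatorname{Re}(t\bar\zeta).$$
The coefficient of $|\zeta|^2$ is at least $10s^2$, and $10s^2|\zeta|^2-8sx\operatorname{Re}(t\bar\zeta)\ge-\frac85x^2|t|^2$. This proves (6.2).

If $n\ge7$, then $\theta\le1$, so all $w_{jc}\ge0$ and (G) follows.

For $n=5,6$ we also use that $\omega$ is coclosed, that is, $\sum_aA_{a,-a,c}=0$. Equivalently,
$$\sum_{j\ne|c|}t_{jc}=A_{c,c,-c}-A_{0,0,c}, \tag{6.3}$$
where $A_{0,0,c}$ is omitted for $n=6$. The estimates above give $\mathcal E\ge\sum_c\mathcal E_c$, where
$$\mathcal E_c=\sum_{j\ne|c|}w_{jc}|t_{jc}|^2+|A_{c,c,-c}|^2+|A_{0,0,c}|^2.$$

- Let $n=5$ and $c=0$. Then $t_{10}=-t_{20}$ by (6.3), and $w_{10}+w_{20}=0$. So $\mathcal E_0=0$.
- Let $n=5$ and $c\ne0$. There is one index $j$, and $w_{jc}\ge-\frac12$. By (6.3), the last two terms of $\mathcal E_c$ sum to at least $\frac12|t_{jc}|^2$. So $\mathcal E_c\ge0$.
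- Let $n=6$. By (6.3), $\mathcal E_c$ has the form $w|t|^2+w'|t'|^2+|t+t'|^2$. Here $w,w'\in[-\frac18,\frac12]$ and $w+w'=1-\frac58(1+\frac15x_c^2)\ge\frac14$. This form has positive diagonal entries and determinant $ww'+w+w'\ge\frac3{16}$. So $\mathcal E_c\ge0$.

This proves (G). Corollary 4.2 gives $b_2(M)=0$, and duality on the orientation cover gives $b_{n-2}(M)=0$. ∎

## 7. Proofs of Theorem A and Corollary D

Real cohomology injects under finite covers. We may therefore assume that $M$ is orientable and, by Poincaré duality, that $1\le p\le n/2$.

**Proof of Theorem A.** For a unit vector $v$, $\operatorname{Ric}(v,v)$ is the trace of $R$ on the $(n-1)$-dimensional space $v\wedge v^\perp$. Hence $\operatorname{Ric}>0$, and $b_1=0$ by Bochner's theorem. Theorem C gives $b_2=0$. This settles $n=5$.

Let $n\ge32$. Theorem C gives $b_3=b_4=0$. For $5\le p\le n/2$,
$$\frac{p(n-p)}4\ge\frac{5(n-5)}4\ge n-1,$$
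so Theorem B gives $b_p=0$. ∎

**Proof of Corollary D.** For $p\le4$ we have $n-p\ge n-4$, and the theorem of [PW] quoted in the introduction applies. For $5\le p\le n/2$,
$$p(n-p)-4(n-4)=(p-4)(n-p-4)\ge0,$$
and Theorem B applies. ∎

**Remark 7.1.** Under the hypotheses of Theorem A, the conclusions of Synge's theorem hold. The universal cover is compact by Myers' theorem, and Theorem A applies to it. If $n$ is even and $M$ is orientable, both $M$ and its universal cover have Euler characteristic $2$, so $M$ is simply connected. If $n$ is odd, then $0=\chi(M)=1-b_n(M)$, so $M$ is orientable.

**Remark 7.2.** If $n\ge33$ and the curvature operator is only $(n-1)$-nonnegative, then every harmonic form is parallel. For $p=1$ this is Bochner's theorem, and for $5\le p\le n/2$ it follows from Theorem B. For $p=2,3,4$ the chosen $\theta$ is strictly less than $1/p$. Proposition 4.1, condition (E), (2.4) and Lemma 5.1 then give $|\omega|\,|\nabla\omega|\equiv0$. So $|\omega|$ is constant and $\nabla\omega=0$.
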